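\documentclass[12pt]{amsart}
\usepackage{amssymb,amscd,a4wide}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{Remarks}[equation]{Remarks}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bU}{\mathbf U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\MC}{\mathcal M_C}
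\newcommand{\MH}{\mathcal M_H}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\DC}{\boldsymbol\omega}
\newcommand{\dslash}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title[The Higgs mechanism for Coulomb branches]{The Higgs mechanism for Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex reductive group and $\bN$ a representation. A point $p$ of the Higgs branch of $(G,\bN)$ breaks $G$ to a subgroup $H$ and leaves a representation $\bN_p$ of $H$. We construct a finite Poisson morphism from the Coulomb branch of $(H,\bN_p)$ onto the closure of a symplectic leaf in the Coulomb branch of $(G,\bN)$, as predicted by Nakajima. This gives an order-reversing map from leaves of the Higgs branch to leaves of the Coulomb branch, with no assumption on $(G,\bN)$. As an application, a Coulomb branch can be smooth only if the Higgs branch is trivial.
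\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularities of the Coulomb branch $\MC(G,\bN)$, the affine Poisson variety which Braverman, Finkelberg and Nakajima \cite{BFN} attach to a connected complex reductive group $G$ and a representation $\bN$. Apart from \cite{BFN}, the proofs rest on standard facts about constructible sheaves, Poisson varieties and invariant theory. Physics serves only as motivation.

\subsection{Background}

The gauge theory given by $(G,\bN)$ has a second space of vacua, the Higgs branch $\MH=\mu^{-1}(0)\dslash G$. Here $\mu$ is the moment map of $\bM=\bN\oplus\bN^*$. The local structure of $\MH$ is well understood (see \cite{SL} and \cite[\S2(i)]{Nak}). A point $[p]$ of $\MH$ is a closed orbit $Gp$. Let $H$ be the stabilizer of $p$ and let $\bM_p=(\g p)^\perp/\g p$ be the symplectic slice. Near $[p]$, the variety $\MH$ is isomorphic to the Higgs branch of $(H,\bM_p)$. Its symplectic leaves are the connected components of the loci where the conjugacy class of $H$ is constant.

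Much less is known on the other side. The Coulomb branch has symplectic singularities \cite{Bel}, hence finitely many leaves \cite{Ka1}. But its definition makes no reference to $\mu$, and offers no way to pass from a point of $\MH$ to a point of $\MC$. In physics this passage is the Higgs mechanism (see e.g.\ \cite{APS,Hasse}). In the vacuum $p$ the theory reduces to the one given by $(H,\bM_p)$, so the Coulomb branch of the latter should appear inside $\MC(G,\bN)$.

Motivated by symplectic duality \cite{BLPW}, Nakajima made this expectation precise in \cite[\S2]{Nak}. He conjectured that there is a morphism from the Coulomb branch of $(H,\bM_p)$ to $\MC(G,\bN)$, and asked whether leaves of $\MC$ arise in this way, in the order opposite to that of $\MH$. As an important special case he asked whether $\MC$ is smooth exactly when $\MH$ is the trivial part $\bM^G$.

For quivers of finite type $ADE$ and of affine type $A$, the leaves of $\MC$ are known through identifications with other varieties \cite{MW,NT}. An algorithm for general quivers was proposed in \cite{BSZ}. For arbitrary $(G,\bN)$ the closest work is due to Webster \cite{We1,We2}. He reduces the classification of leaves to that of zero-dimensional leaves of smaller theories, and gives preliminary results comparing transversal slices with Higgs branches. A `good' theory has one zero-dimensional leaf and an `ugly' theory has none, while for `bad' theories the problem is left open. To our knowledge the conjectured morphism has not been constructed in general.

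\subsection{Results}

Let $Gp\subset\mu^{-1}(0)$ be a closed orbit with stabilizer $H$. The slice is always of cotangent type, $\bM_p\cong\bN_p\oplus\bN_p^*$ (see \S\ref{sub:normalize}). Hence $\MC(H,\bN_p)$ is defined. If $H$ is disconnected, it means $\MC(H^0,\bN_p)/\pi_0(H)$, as in \cite[Remark~2.8(3)]{BFN}.

\begin{Theorem}\label{thm:main}
Let $G$ be a connected reductive group and $\bN$ any representation.

\textup{(1)} There is a finite Poisson morphism
\[
  \MC(H,\bN_p)\to\MC(G,\bN),
\]
compatible with the gradings of the monopole formula and with the integrable systems. Its image is the closure of a symplectic leaf $S_p$ of dimension $2\rank H$.

\textup{(2)} The leaf $S_p$ depends only on the leaf $\Sigma$ of $\MH$ through $[p]$. Denote it by $S_\Sigma$. If $\Sigma\subset\overline{\Sigma'}$, then $S_{\Sigma'}\subset\overline{S_\Sigma}$.

\textup{(3)} Let $Z$ be a maximal torus of $H$. The transversal slice to $S_p$ is the germ of $\MC(Z_G(Z)/Z,\bN^Z)$ at a zero-dimensional leaf.
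\end{Theorem}

In particular, a closed orbit with finite stabilizer gives a zero-dimensional leaf, whether the theory is good or bad. We also obtain one direction of Nakajima's question on smoothness \cite[Question~2.2]{Nak}.

\begin{Corollary}\label{cor:smooth}
If $\MC(G,\bN)$ is smooth, then $\MH=\bM^G$, and $G$ has only finitely many orbits in $\bN/\bN^G$.
\end{Corollary}

A version for mass deformations is given in Theorem~\ref{thm:mass}.

\begin{Remarks}
(1) The stronger statements asked about in \cite[\S2]{Nak} do not hold in general. The map $\Sigma\mapsto S_\Sigma$ need be neither injective nor surjective, the converse of Corollary~\ref{cor:smooth} fails even for faithful $\bN$, and the group governing the slice is not always $N_G(H)/H$. See \S\ref{sub:examples}.

(2) We do not classify the leaves outside the image of $\Sigma\mapsto S_\Sigma$. Nor do we prove that different components of the locus of closed orbits with finite stabilizer give different leaves.

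(3) By Theorem~\ref{thm:main}(2), the set $\{(y,[p])\mid y\in\overline{S_p}\}$ is the closed Poisson subvariety $\bigcup_\Sigma\overline{S_\Sigma}\times\overline\Sigma$ of $\MC\times\MH$. It is a natural candidate for the full space of vacua, including the mixed branches.
\end{Remarks}

\subsection{Construction}

The coordinate ring of $\MC$ acts on an affine analog of the Springer sheaf, which lives on the loop space $\bN_\cK$. Costalks of this sheaf are the modules studied in \cite{HKW,GK}. We test the sheaf at a covector $p=(v,\xi)$ instead, by taking cohomology with compact support over a half-space in $v+z^{-1}\bN[z^{-1}]$. This is a microlocal stalk in the sense of \cite{KS}. It is also a relative of the modules built from based quasimaps in \cite{BDGHK,HKW,BT}, but no stability parameter is involved.

The Birkhoff decomposition shows that only cocharacters of $H$ contribute. If $H$ is finite, we get a one-dimensional module, that is, a point of $\MC$. Moving $p$ along a complete curve in the projectivized Higgs branch deforms this module to first order in $\hbar$, which forces the point to be a leaf. For general $H$ this gives a rational map from $\MC(H,\bN_p)$. We prove that it is regular by the codimension $1$ reduction of \cite[\S5]{BFN}.

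\subsection{The organization of the paper}

\S\ref{sec:prelim} collects what we need from \cite{BFN}. The half-space functor is introduced and computed in \S\ref{sec:sheaf}. Finite stabilizers are treated in \S\ref{sec:stable}. In \S\ref{sec:leaf} we define $S_p$ and prove Theorem~\ref{thm:main}(2),(3). Part (1) is proved in \S\ref{sec:codim}. Applications and examples are in \S\ref{sec:appl}.

\subsection*{Notation}

\begin{enumerate}
\item $T$ is a maximal torus of $G$, with Lie algebra $\ft$, coweight lattice $Y$ and Weyl group $W$. In sums and products $\chi$ runs over the weights of $\bN$ with multiplicity, and $\alpha$ over all roots. Roots and nonzero weights are called generalized roots.
\item $\cO=\CC[[z]]$, $\cK=\CC((z))$, $\Gr_G=G_\cK/G_\cO$ and $\Gr^\lambda=G_\cO z^\lambda$.
\item $\cA=\cA(G,\bN)$ is the coordinate ring of $\MC(G,\bN)$, and $\cA_\hbar$ is its quantization. The integrable system is the morphism $\MC\to\ft/W$.
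\item Sheaves are complexes of sheaves of $\CC$-vector spaces in the classical topology, and $\DC_X$ is the dualizing complex of $X$.
\end{enumerate}

\section{Coulomb branches and rational functions}\label{sec:prelim}

In this section we recall how $\cA$ sits inside a ring of rational functions, and record two consequences.

\subsection{Leading terms}\label{sub:leading}

Let $\CC(\ft)[Y]=\bigoplus_{\lambda\in Y}\CC(\ft)e^\lambda$, with the Poisson bracket
\[
 \{e^\lambda,f\}=(\partial_\lambda f)e^\lambda,\qquad \{e^\lambda,e^\nu\}=\{f,f'\}=0\qquad(f,f'\in\CC(\ft)).
\]
The map $\mathbf z^*\iota_*^{-1}$ of \cite[\S5]{BFN} is a Poisson embedding of $\cA$ into $\CC(\ft)[Y]^W$. We always regard $\cA$ as a subring in this way. Put
\begin{equation}\label{eq:kappa}
 \kappa_\lambda=\frac{\prod_\chi\chi^{\max(-\chi(\lambda),0)}}{\prod_\alpha\alpha^{\max(\alpha(\lambda),0)}},
 \qquad
 \Delta(\lambda)=\frac12\sum_\chi|\chi(\lambda)|-\frac12\sum_\alpha|\alpha(\lambda)|.
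\end{equation}
By \cite[Lemma~2.6, \S4(vi), (6.3)]{BFN}, the algebra $\cA$ is free over $\CC[\ft]^W$ and is spanned by elements
\begin{equation}\label{eq:monopole}
 m_{\lambda,f}=\sum_{w\in W/W_\lambda}w(f\kappa_\lambda e^\lambda)+(\text{lower terms}),
 \qquad\lambda\in Y,\ f\in\CC[\ft]^{W_\lambda}.
\end{equation}
The lower terms involve only those $e^\nu$ for which $\nu$ is congruent to $\lambda$ modulo coroots and lies in the convex hull of $W\lambda$ without being a vertex.

The algebra $\cA$ is graded by $\pi_1(G)$, the quotient of $Y$ by the coroot lattice. In the cohomological grading, $\ft^*$ has degree $2$ and $e^\lambda$ has degree $0$. The symbol $\deg$ is reserved for the grading of the monopole formula:
\[
 \deg\ft^*=1,\qquad\deg e^\lambda=\tfrac12\textstyle\sum_\chi\chi(\lambda),\qquad\text{so that}\quad\deg\kappa_\lambda e^\lambda=\Delta(\lambda).
\]
On each $\pi_1(G)$-component it differs from half the cohomological degree by a constant. We take $m_{\lambda,f}$ homogeneous whenever $f$ is.

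\subsection{Levi subgroups}

For a subtorus $Z\subset T$, let $D_Z$ be the product of the generalized roots which are nontrivial on $Z$. Part (1) below is in the proofs of \cite[Th.~5.26, Prop.~6.12]{BFN}, and part (2) follows from \cite[\S3(vii)]{BFN}. See also \cite[Lemmas~2.1, 2.3]{We2}.

\begin{Lemma}\label{lem:levi}
\textup{(1)} Let $L=Z_G(Z)$, with Weyl group $W_L$. Inside $\CC(\ft)[Y]$ we have
\[
 \cA(L,\bN^Z)[D_Z^{-1}]=\cA(G,\bN)\otimes_{\CC[\ft]^W}\CC[\ft]^{W_L}[D_Z^{-1}],
\]
and this ring is \'etale over $\cA(G,\bN)$.

\textup{(2)} Suppose that $Z$ is central and acts trivially on $\bN$. Choose a quotient torus $T'$ of $G$ such that $Z\to T'$ is an isogeny, and let $\ft'$, $Y'$ be its Lie algebra and coweight lattice. Then $\cA(G,\bN)$ is the part of $\cA(G/Z,\bN)\otimes\CC[\ft'][Y']$ supported on $Y$. The morphism
\[
 \MC(G/Z,\bN)\times T^*T'^\vee\to\MC(G,\bN)
\]
is the quotient by a finite group acting freely.
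\end{Lemma}

\subsection{Translations}

For a representation $\bU$ of $G$, define a $\CC(\ft)$-algebra automorphism of $\CC(\ft)[Y]$ by
\[
 \sigma_\bU(e^\lambda)=\prod_\eta\eta^{\eta(\lambda)}\cdot e^\lambda,
\]
where $\eta$ runs over the nonzero weights of $\bU$ with multiplicity. It is Poisson, because $\sum_\eta\eta(\lambda)\eta(\nu)/\eta$ is symmetric in $\lambda$ and $\nu$.

\begin{Lemma}\label{lem:translate}
Suppose that $\bU^T=0$, and let $D$ be the product of the weights of $\bU$. Then $\sigma_\bU$ maps $\cA[D^{-1}]$ into itself.
\end{Lemma}

\begin{proof}
On a finite union of Schubert varieties, $[g]\mapsto z^{-k}\bU_\cO/g\bU_\cO$ is a $G_\cO$-equivariant vector bundle for large $k$. Its Euler class restricts to $D^k\prod\eta^{\eta(\lambda)}$ at $z^\lambda$. Hence $D^k\sigma_\bU$ is the cap product with this class.
\end{proof}

\subsection{Rank one}

Suppose $Y=\ZZ\lambda_0$. Let $t$ be a linear coordinate on $\ft$, and put $x=e^{\lambda_0}$, $\Delta_0=\Delta(\lambda_0)$. For $c=\pm1$, let $v_c$ be the order of vanishing at the point $(t,x)=(0,c)$. If $\Delta_0<0$, then $G$ is semisimple and $\Delta_0$ is $-1$ or $-2$. The value $-2$ occurs only for $\SL(2)$.

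\begin{Lemma}\label{lem:rankone}
\textup{(1)} If $\Delta_0\ge0$, then $\cA=\bigl(\bigoplus_\nu\CC[t]\kappa_\nu e^\nu\bigr)^W$.

\textup{(2)} If $\Delta_0=-1$, then $\cA=\{f\in\CC[t^{\pm1},x^{\pm1}]^W\mid v_1(f)\ge0,\ v_{-1}(f)\ge0\}$.

\textup{(3)} If $\Delta_0=-2$, then $\cA=\{f\in\CC[t^{\pm1},x^{\pm1}]^W\mid v_1(f)\ge0\}$.
\end{Lemma}

\begin{proof}
(1) If $e^\nu$ occurs in a homogeneous $m_{\lambda,f}$, then $\deg m_{\lambda,f}\ge\Delta(\lambda)\ge\Delta(\nu)$. So $\cA$ is contained in the right hand side. Subtracting leading terms gives the equality.

(2),(3) By \cite[Lemma~6.9 and the proof of Prop.~6.15]{BFN}, the algebra $\cA$ is generated respectively by
\[
 t^2,\quad x+x^{-1},\quad\frac{x-x^{-1}}t\qquad\text{and by}\qquad t^2,\quad\frac{x-x^{-1}}t,\quad\frac{x+x^{-1}-2}{t^2}.
\]
These satisfy the conditions, and they generate a ring containing $\CC[t,x^{\pm1}]^W$. Conversely, let $t^{-n}F(x)$ be invariant, with $n>0$. The condition $v_c\ge0$ says that $F$ vanishes to order $n$ at $c$. In case (2), $F$ is then $(x-x^{-1})^n$ times a polynomial in $x+x^{-1}$. In case (3) the same holds with the factor $(x+x^{-1}-2)^{n/2}$ or $(x-x^{-1})(x+x^{-1}-2)^{(n-1)/2}$, according to the parity of $n$.
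\end{proof}

\section{A sheaf on the zero level of the moment map}\label{sec:sheaf}

In this section we turn elements of $\cA$ into cohomology classes of a sheaf on $\mu^{-1}(0)$, and compute the stalks of this sheaf.

\subsection{Convolution in terms of sheaves}

Let
\[
 \cT=\{([g],s)\in\Gr_G\times\bN_\cK\mid s\in g\bN_\cO\},
\]
with projections $\pi$ to $\Gr_G$ and $\Pi$ to $\bN_\cK$. The variety of triples is $\cR=\Pi^{-1}(\bN_\cO)$.

The letter $X$ will denote a closed subset of $\Gr_G$ which is a finite union of $G_\cO$-orbits. For large $k$ we have $z^k\bN_\cO\subset g\bN_\cO\subset z^{-k}\bN_\cO$ for all $[g]\in X$. Every sheaf on $\bN_\cK$ below is supported on some $z^{-k}\bN_\cO$ and is the $*$-pull-back of a sheaf on $z^{-k}\bN_\cO/z^k\bN_\cO$. All operations are performed on these finite dimensional quotients, and the results do not depend on $k$.

Put $\cS_X=\Pi_*\pi^*\DC_X$. For the base point $[1]$ this is $\cS_0=\CC_{\bN_\cO}$. An inclusion $X\subset X'$ gives a morphism $\cS_X\to\cS_{X'}$. As $\pi$ is a vector bundle, base change gives
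\begin{equation}\label{eq:hom}
 \Hom^*_{G_\cO}(\cS_0,\cS_X)=H^{G_\cO}_{-*}(\cR\cap\pi^{-1}(X)),
\end{equation}
with the degree convention of \cite[\S2(ii)]{BFN}. Denote this group by $\cA_X$. Then $\cA=\bigcup\cA_X$. If $[1]\in X$, the unit of $\cA$ is the natural morphism $u_X\colon\cS_0\to\cS_X$.

The following is the sheaf version of the action in \cite{HKW,GK}. We omit shifts.

\begin{Lemma}\label{lem:action}
Let $a\in\cA_{X'}$. For every $X$, and for $X''$ large enough, there is a $G_\cO$-equivariant morphism $\theta(a)\colon\cS_X\to\cS_{X''}$ such that $\theta(a)\circ b=b*a$ for all $b\in\cA_X$. The same holds for $\cA_\hbar$ and $G_\cO\rtimes\CC^\times$.
\end{Lemma}

\begin{proof}
Consider the maps
\[
 p_1,\,m\colon G_\cK\times_{G_\cO}\cR\to\cT,\qquad [g_1,([g_2],s)]\mapsto([g_1],g_1s),\quad([g_1g_2],g_1s),
\]
restricted to $[g_1]\in X$, $[g_2]\in X'$. Both are proper, and $\Pi p_1=\Pi m$. The class $a$ is a morphism $\CC\to\DC$ on $\cR\cap\pi^{-1}(X')$. Its twisted product with $\DC_X$ is a morphism $p_1^*\pi^*\DC_X\to\DC$ on the source of $p_1$. Let $\theta(a)$ be the composite
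\[
 \Pi_*\pi^*\DC_X\to\Pi_*p_{1*}p_1^*\pi^*\DC_X\to\Pi_*p_{1*}\DC=\Pi_*m_*\DC\to\Pi_*\pi^*\DC_{X''}.
\]
On cohomology with support in $\bN_\cO$ it pulls $b$ back by $p_1$, multiplies by $a$, and pushes forward by $m$. This is the definition of $b*a$ in \cite[\S3(iii)]{BFN}.
\end{proof}

\subsection{The half-space functor}

Write a point of $\bM$ as $p=(v,\xi)$. Then $\mu(p)=0$ means $\langle\xi,\g v\rangle=0$. For such $p$, put
\[
 \cQ_p=\{s=v+s_1z^{-1}+s_2z^{-2}+\cdots\in\bN[z^{-1}]\mid\operatorname{Re}\langle\xi,s_1\rangle\ge0\}.
\]
Let $G_1$ be the kernel of the evaluation $G[z^{-1}]\to G$ at $z=\infty$. An element of $G_1$ changes $s_1$ by a vector in $\g v$. Thus the moment map equation implies that
\begin{equation}\label{eq:invariant}
 \text{$\cQ_p$ is stable under $G_1$.}
\end{equation}

Let $\cQ=\{(p,s)\mid s\in\cQ_p\}$, with projections $q_1$ to $\mu^{-1}(0)$ and $q_2$ to $\bN_\cK$. We define
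\[
 \Phi=q_{1!}\,q_2^*.
\]
Let $t\in\CC^\times$ act by $p\mapsto tp$ and $s(z)\mapsto t\,s(t^2z)$. On $\bN_\cK$ this is the loop rotation of \cite{BFN}, for which $\bN$ has weight $1/2$. The action preserves $\langle\xi,s_1\rangle$, hence $\cQ$. So $\Phi$ sends $G\times\CC^\times$-equivariant sheaves to $G\times\CC^\times$-equivariant sheaves.

Since $\cQ_p\cap\bN_\cO=\{v\}$, the sheaf $\Phi(\cS_0)$ is constant of rank one. An element $a\in\cA_X$ therefore gives a class
\[
 \Phi(a)\in H^*_G\bigl(\mu^{-1}(0),\Phi(\cS_X)\bigr).
\]

\subsection{Stalks}\label{sub:stalks}

Suppose that $Gp$ is closed. Let $H$ be the stabilizer and $Z$ a maximal torus of $H$. We take $T$ containing $Z$, and write $\fz$, $Y_Z$ for the Lie algebra and coweight lattice of $Z$. Put
\[
 V_p(X)=H^*_Z\bigl(\Phi(\cS_X)_p\bigr),\qquad\varepsilon_p\colon\cA_X\to V_p(X),\quad a\mapsto\Phi(a)|_p.
\]
For dominant $\lambda$, let $\Omega_\lambda$ be the union of the orbits $H^0z^\nu\subset\Gr_G$ with $\nu\in W\lambda\cap Y_Z$. It is a finite disjoint union of flag manifolds of $H^0$, possibly empty. Put $d_\lambda=\sum_\chi\max(-\chi(\lambda),0)$, and let $\rho$ be half the sum of the positive roots.

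\begin{Proposition}\label{prop:stalk}
Let $X\subset X'$, where $X$ may be empty. Then $V_p(X)\to V_p(X')$ is injective. Its cokernel has a filtration with subquotients
\[
 H^*_Z(\Omega_\lambda)\,[\,4\langle\rho,\lambda\rangle-2d_\lambda\,],\qquad\Gr^\lambda\subset X'\setminus X.
\]
In particular, the cokernel is free over $\CC[\fz]$.
\end{Proposition}

\begin{proof}
Let $\cY=\Pi^{-1}(\cQ_p)$ and $\cE=\pi_!\CC_\cY$. By base change and the projection formula,
\begin{equation}\label{eq:projection}
 \Phi(\cS_X)_p=R\Gamma(X,\DC_X\otimes\cE).
\end{equation}
We use the Birkhoff strata $\Gr_\lambda=G[z^{-1}]z^\lambda$. The stratum $\Gr_\lambda$ has a $G$-equivariant projection $r$ to the flag manifold $Gz^\lambda$. The fibers of $r$ are $G_1$-orbits, and the loop rotation contracts them. Hence $X_\lambda=X\cap\Gr_\lambda$ is nonempty if and only if $\Gr^\lambda\subset X$. In that case $r\colon X_\lambda\to Gz^\lambda$ is a fiber bundle with contractible fibers.

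We first claim that
\begin{equation}\label{eq:E}
 \cE|_{X_\lambda}\cong r^*\CC_{\Omega_\lambda}[-2d_\lambda].
\end{equation}
By \eqref{eq:invariant} it is enough to find the fiber of $\cY$ over a point $z^\nu$, where $\nu$ is a cocharacter of $G$ conjugate to $\lambda$. Let $\bN_{\le n}$ be the sum of the eigenspaces of $\nu$ with weights at most $n$. An element $s=v+\sum s_jz^{-j}$ lies in $z^\nu\bN_\cO$ if and only if $v\in\bN_{\le0}$ and $s_j\in\bN_{\le-j}$ for all $j\ge1$. There are three cases.
\begin{enumerate}
\item[(a)] If $v\notin\bN_{\le0}$, the fiber is empty.
\item[(b)] If $v\in\bN_{\le0}$ and $\xi$ is nonzero on $\bN_{\le-1}$, the fiber is a closed half-space. Its cohomology with compact support vanishes.
\item[(c)] Otherwise the fiber is a complex affine space of dimension $d_\lambda$.
\end{enumerate}
Case (c) occurs exactly when $\lim_{t\to0}\nu(t)^{-1}p$ exists. The limit then lies in $Gp$, as the orbit is closed. By \cite[Th.~3.3]{BMRT}, a limit which stays in the orbit is conjugate to $p$ under the unipotent radical of
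\[
 \{g\in G\mid\textstyle\lim_{t\to0}\nu(t)^{-1}g\nu(t)\text{ exists}\}.
\]
This parabolic subgroup is the stabilizer of $z^\nu$ in $G$. So we can conjugate $\nu$ into $H$ without moving the point $z^\nu$. Conversely, every cocharacter of $H$ falls under (c). Thus (c) holds exactly on $\Omega_\lambda$, and \eqref{eq:E} follows.

Next we restrict $\DC_X$. Let $U_\lambda=z^\lambda G_1z^{-\lambda}\cap G_\cO$, a unipotent group of dimension $2\langle\rho,\lambda\rangle$. The action identifies $U_\lambda\times G_1z^\lambda$ with an open neighborhood of $z^\lambda$ in $\Gr_G$. In this chart $X$ is $U_\lambda\times(X\cap G_1z^\lambda)$, and $X_\lambda$ is $(U_\lambda\cap G)\times(X\cap G_1z^\lambda)$. The $G$-translates of the chart cover $X_\lambda$. So the inclusion $X_\lambda\subset X$ is normally nonsingular, of complex codimension $c_\lambda=2\langle\rho,\lambda\rangle-\dim Gz^\lambda$. The Thom isomorphism gives $\DC_X|_{X_\lambda}\cong\DC_{X_\lambda}[2c_\lambda]$.

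Since the fibers of $r$ are contractible, $r_!\DC_{X_\lambda}\cong\DC_{Gz^\lambda}$. Together with \eqref{eq:E}, we get
\[
 R\Gamma_c(X_\lambda,\DC_X\otimes\cE)\cong R\Gamma(\Omega_\lambda,\CC)\,[\,4\langle\rho,\lambda\rangle-2d_\lambda\,].
\]
This isomorphism is $Z$-equivariant and compatible with $\DC_X\to\DC_{X'}$. Therefore the cone of $\Phi(\cS_X)_p\to\Phi(\cS_{X'})_p$ is a successive extension of these complexes, for $\Gr^\lambda\subset X'\setminus X$. Their equivariant cohomology is free and lies in even degrees, so all the long exact sequences split into short ones.
\end{proof}

\section{Stable points}\label{sec:stable}

Let $\mu^{-1}(0)^s$ be the open set of \emph{stable} points, those with closed orbit and finite stabilizer. In this section we attach a zero-dimensional leaf to each of them.

\begin{Lemma}\label{lem:hbar}
Let $U$ be a connected component of $\mu^{-1}(0)^s$. Then $\hbar\ne0$ in $H^2_{G\times\CC^\times}(U)$.
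\end{Lemma}

\begin{proof}
If $G$ is trivial, $U$ is a vector space and the assertion is clear. Otherwise $0\notin U$. The variety $U$ is smooth and $U/G$ is open in $\MH$. So the closure $C$ of $U/G$ is an irreducible component of $\MH$, and hence a Poisson subvariety. Both $C$ and $U/G$ are finite unions of symplectic leaves, and leaves have even dimension. Thus $C$ is a cone of dimension at least $2$, and the complement of $U/G$ in it has codimension at least $2$.

A general complete intersection curve in the projective variety $(C\setminus0)/\CC^\times$ is therefore contained in $U/(G\times\CC^\times)$. The cohomology of this quotient is $H^*_{G\times\CC^\times}(U)$, and $\hbar$ is a nonzero multiple of an ample class. It has nonzero degree on the curve.
\end{proof}

\begin{Theorem}\label{thm:stable}
There is a homomorphism of graded $\CC[\hbar]$-algebras
\[
 h\colon\cA_\hbar\to H^*_{G\times\CC^\times}(\mu^{-1}(0)^s).
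\]
For a stable point $p$, its composite with the restriction to $H^*(\{p\})=\CC$ defines a point $o_p\colon\cA\to\CC$ of $\MC$. This point is a symplectic leaf.
\end{Theorem}

\begin{proof}
Let $X$ contain the base point. If $p$ is stable, $\Omega_\lambda$ is empty for $\lambda\ne0$. By Proposition~\ref{prop:stalk}, the morphism $\Phi(u_X)\colon\CC\to\Phi(\cS_X)$ is an isomorphism over $\mu^{-1}(0)^s$. Working $G\times\CC^\times$-equivariantly over this open set, we put
\[
 h(a)=\Phi(u_X)^{-1}\circ\Phi(a).
\]
It does not depend on $X$, and $h(1)=1$. Lemma~\ref{lem:action} gives $\theta(a)\circ u_X=a$ and $\theta(a)\circ b=b*a$. Hence
\[
 \Phi(b*a)=\Phi(\theta(a))\circ\Phi(u_X)\circ h(b)=\Phi(a)\circ h(b),
\]
so $h(b*a)=h(a)h(b)$. All degrees are even, so $h$ is a homomorphism with commutative image.

Let $a,b\in\cA_\hbar$ be homogeneous, and write $[a,b]=\hbar c$. Then $\hbar\,h(c)=0$. If $c$ has cohomological degree $0$, then $h(c)$ is the constant $o_p(c)$ on the component containing $p$, and this constant vanishes by Lemma~\ref{lem:hbar}. In other degrees $o_p(c)=0$ trivially. Thus $o_p$ kills all Poisson brackets, and the point is a leaf.
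\end{proof}

Note that $o_p$ depends only on the connected component of $\mu^{-1}(0)^s$ containing $p$. It vanishes on every $\pi_1(G)$-component of $\cA$ except the neutral one.

\section{The leaf attached to a closed orbit}\label{sec:leaf}

We keep the notation $p$, $H$, $Z$ of \S\ref{sub:stalks}, and put $L=Z_G(Z)$. We define $S_p$ by reduction to a stable point, and then recover it from the stalk $V_p$.

\subsection{Definition}\label{sub:def}

By Luna's criterion \cite{Lu2}, if a torus fixes $p$ and $Gp$ is closed, the orbit of $p$ under the centralizer of the torus is closed. Hence $p\in\bM^Z$ is a stable point for $(L/Z,\bN^Z)$. Let $o_p$ be the corresponding point of $\MC(L/Z,\bN^Z)$.

Apply Lemma~\ref{lem:levi}(2) to $(L,\bN^Z)$, and identify $\ft'$ with $\fz$. The restriction of $o_p\otimes\mathrm{id}$ is a Poisson homomorphism
\begin{equation}\label{eq:psi}
 \psi_p\colon\cA(L,\bN^Z)\to\CC[\fz][Y_Z].
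\end{equation}
Indeed, the sequence $Y_Z\to\pi_1(L)\to\pi_1(L/Z)$ is exact. So $\psi_p$ maps the $\pi_1(L)$-component of $\nu\in Y_Z$ to $\CC[\fz]e^\nu$ and kills all other components. For $\nu\in Y_Z$ and $f\in\CC[\ft]^{W_L}$, it sends $fe^\nu$ to $f|_\fz\,e^\nu$. In particular it is surjective.

Inverting $D_Z$ and using Lemma~\ref{lem:levi}(1), we get a Poisson homomorphism
\[
 \varphi_p\colon\cA\to\CC[\fz][D_Z^{-1}][Y_Z],
\]
whose image spans the target over $\CC[\fz][D_Z^{-1}]$. It preserves $\deg$, and on $\CC[\ft]^W$ it is the restriction to $\fz$. Its kernel is a prime Poisson ideal. As $\MC$ has finitely many leaves, this is the ideal of the closure of a leaf. We denote the leaf by $S_p$.

By Lemma~\ref{lem:levi}, the open set $\{D_Z\ne0\}$ of $\MC(L/Z,\bN^Z)\times T^*T'^\vee$ has an \'etale Poisson morphism to $\MC$. It maps the leaf $\{o_p\}\times T^*T'^\vee$ dominantly to $S_p$. Hence $\dim S_p=2\rank H$, and Theorem~\ref{thm:main}(3) follows.

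Put $\hgt(\lambda)=\frac12\sum_\alpha|\alpha(\lambda)|$, using the roots of $G$. If $\nu$ lies in the convex hull of $W\lambda$ and is not a vertex, then $\hgt(\nu)<\hgt(\lambda)$.

\begin{Lemma}\label{lem:phi}
\textup{(1)} The image of $\varphi_p$ is fixed pointwise by $N_H(Z)$.

\textup{(2)} For $\lambda\in Y$ we have
\[
 \varphi_p(m_{\lambda,1})=\sum_{\nu\in W\lambda\cap Y_Z}\kappa_\nu|_\fz\,e^\nu+\bigl(\text{terms $e^\nu$ with $\hgt(\nu)<\hgt(\lambda)$}\bigr).
\]
\end{Lemma}

The function $\kappa_\nu|_\fz$ is well defined and nonzero, since each of its factors is nonzero on $\nu$.

\begin{proof}
(1) Given $n\in N_H(Z)$, choose $l\in L$ so that $ln$ normalizes $T$. Then $ln$ acts on the pair $(L,\bN^Z)$ and preserves the orbit $Lp$. Hence $\psi_p$ is equivariant for it. It acts on $\CC(\ft)[Y]$ through $W$, so it fixes $\cA$ pointwise. On $Z$ it acts as $n$ does.

(2) For large $j$, write $D_Z^jm_{\lambda,1}$ as a sum of elements \eqref{eq:monopole} for $(L,\bN^Z)$. Their indices $\lambda'$ can be taken in the convex hull of $W\lambda$. The image of such an element under $\psi_p$ is zero, or a multiple of $e^\nu$ where $\nu\in Y_Z$ is congruent to $\lambda'$ modulo coroots of $L$. In the latter case $\nu$ is the average of $W_L\lambda'$. So $\nu$ lies in the convex hull, and it can be a vertex only if $\lambda'=\nu$. At a vertex $\nu\in Y_Z$, the coefficient in $\varphi_p(m_{\lambda,1})$ is therefore the restriction of the coefficient in $m_{\lambda,1}$.
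\end{proof}

\subsection{Comparison with the stalk}

\begin{Proposition}\label{prop:compare}
There are isomorphisms, compatible with enlarging $X$,
\[
 V_p(X)\otimes_{\CC[\fz]}\CC(\fz)\cong\bigoplus_{\nu\in Y_Z,\ z^\nu\in X}\CC(\fz)e^\nu,
\]
under which $\varepsilon_p$ becomes $\varphi_p$.
\end{Proposition}

\begin{proof}
The definition of $\varepsilon_p$ uses only $Z$-equivariance. We apply it to the three pairs $(G,\bN)$, $(L,\bN)$, $(L,\bN^Z)$. For the last two we take $X^Z=X\cap\Gr_L$ in place of $X$, and mark the objects by one and two primes.

The morphism $\DC_{X^Z}\to\DC_X$ gives $\cS'\to\cS_X$. The restriction of $\cS'$ to the closed subspace $\bN^Z_\cK$ is $\cS''$. By functoriality we get a commutative diagram
\[
\begin{CD}
 \Hom^*_Z(\cS_0,\cS_X)@<<<\Hom^*_Z(\cS_0,\cS')@>>>\Hom^*_Z(\cS_0'',\cS'')\\
 @V{\varepsilon_p}VV@V{\varepsilon'_p}VV@VV{\varepsilon''_p}V\\
 V_p(X)@<<<V_p'@>>>V_p''.
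\end{CD}
\]
All horizontal arrows become isomorphisms over $\CC(\fz)$. For the left ones, the cone of $\DC_{X^Z}\to\DC_X$ is a direct image from $X\setminus X^Z$, so a nonzero element of $\CC[\fz]$ annihilates it. For the right ones this is the usual localization theorem, as they are restrictions to $Z$-fixed loci.

Under \eqref{eq:hom}, the upper arrows are the push-forward and the pull-back with support in \cite[(5.24)]{BFN}. These are the maps which give the inclusion $\cA\subset\cA(L,\bN^Z)[D_Z^{-1}]$.

It remains to identify $\varepsilon_p''$. Each component of $\Gr_L$ maps isomorphically to a component of $\Gr_{L/Z}$, and the corresponding sheaves on $\bN_\cK^Z$ are the same. The components lying over the neutral one are indexed by $Y_Z$. Since $p$ is stable for $L/Z$, Proposition~\ref{prop:stalk} gives $V''_p=\bigoplus\CC[\fz]e^\nu$, summed over $\nu\in Y_Z$ with $z^\nu\in X$. Under this identification $\varepsilon''_p$ restricts to $\psi_p$, by the definition of $o_p$.
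\end{proof}

In particular $\psi_p$ does not depend on the choice of $T'$. Since $V_p(X)$ is torsion free, we also have
\begin{equation}\label{eq:kernel}
 \varphi_p(a)=0\iff\varepsilon_p(a)=0\qquad(a\in\cA_X).
\end{equation}

\subsection{A degree estimate}

Suppose $Y_Z=\ZZ\lambda_0$, and put $x=e^{\lambda_0}$. For a nonzero Laurent polynomial $f$ in $x$, let $\wid(f)$ be the largest $|j|$ such that $x^j$ occurs in $f$.

\begin{Corollary}\label{cor:degree}
Every nonzero homogeneous $f\in\varphi_p(\cA)$ satisfies
\begin{equation}\label{eq:degree}
 \deg f\ge\wid(f)\,\Delta(\lambda_0).
\end{equation}
\end{Corollary}

\begin{proof}
Fix a $W$-invariant norm on $Y\otimes\mathbb R$. Let $X(n)$ be the union of the $\Gr^\lambda$ with $|\lambda|\le n|\lambda_0|$. It is closed, and $X(-1)$ is empty. Write $f=\varphi_p(a)$ with $a\in\cA_X$ homogeneous, and put $n=\wid(f)$. We may assume $X\supset X(n)$.

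The quotient $V_p(X)/V_p(X(n))$ is torsion free. Hence Proposition~\ref{prop:compare} shows that $\varepsilon_p(a)$ lies in $V_p(X(n))$ but not in $V_p(X(n-1))$. In the filtration of $V_p(X(n))/V_p(X(n-1))$ given by Proposition~\ref{prop:stalk}, only $\lambda$ conjugate to $\pm n\lambda_0$ contribute. The subquotient for $\lambda$ starts in cohomological degree $2d_\lambda-4\langle\rho,\lambda\rangle$, which is the cohomological degree of $\kappa_\lambda e^\lambda$. So $\deg a\ge\Delta(\lambda)=n\Delta(\lambda_0)$.
\end{proof}

\subsection{The closure order}

Restriction from $H^0$ to $Z$ is injective on equivariant cohomology. By \eqref{eq:kernel}, $a$ vanishes on $S_p$ if and only if $\Phi(a)|_p$ vanishes $H^0$-equivariantly. Hence $S_p$ depends only on $[p]\in\MH$.

\begin{Proposition}\label{prop:order}
We have $S_{p'}\subset\overline{S_p}$ for all $[p']$ in a neighborhood of $[p]$.
\end{Proposition}

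\begin{proof}
The ideal $\operatorname{Ker}\varphi_p$ is finitely generated, so it is enough to treat one of its elements $a$. Let $K$ be a maximal compact subgroup of $H$. The class $\Phi(a)$ vanishes at $p$ in $K^0$-equivariant cohomology. As $K^0$ is compact, it vanishes on a $K^0$-stable neighborhood $B$ of $p$ in $\mu^{-1}(0)$.

Let $E$ be an $H$-stable complement to $\g p$ in $\bM$, with a $K$-invariant hermitian norm. By the slice theorem \cite{Lu1}, a point of $\MH$ near $[p]$ is represented by $p'=p+e$, where $He\subset E$ is a closed orbit near the origin of $E\dslash H$. The stabilizer of $p'$ is $H_e$. Take $e$ of minimal norm in its orbit. Then $e$ is small, and $K_e$ is a maximal compact subgroup of $H_e$ \cite{KN}. So $p'\in B$, and $\Phi(a)|_{p'}$ vanishes $K_e^0$-equivariantly. Hence $\varphi_{p'}(a)=0$.
\end{proof}

On a leaf $\Sigma$ of $\MH$ the dimension of $S_p$ is constant. By Proposition~\ref{prop:order}, $S_p$ is locally constant on $\Sigma$, hence constant. The same proposition gives the reversal of the order. This proves Theorem~\ref{thm:main}(2).

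\section{Identification of the leaf closure}\label{sec:codim}

We prove Theorem~\ref{thm:main}(1) in this section. After a translation, $\varphi_p$ will take values in $\cA(H,\bN_p)$. This can be checked in codimension $1$ on $\fz$, where it becomes a statement about stabilizers of rank one.

\subsection{Normalization}\label{sub:normalize}

As $H$-modules, $\bM\cong\bM_p\oplus\g/\h\oplus(\g/\h)^*$, and $\g/\h$ is self-dual. If an irreducible $H$-module $V$ occurs $k$ times in $\g/\h$, the multiplicities of $V$ and $V^*$ in $\bN$ therefore add up to at least $2k$. So $\bN$ contains $\g/\h$ once a suitable summand is replaced by its dual. We fix decompositions of $H$-modules
\begin{equation}\label{eq:decomp}
 \bN=\bN_0\oplus\bU,\qquad\bN_0\oplus\bU^*\cong\bN_p\oplus\g/\h.
\end{equation}
Then $\bM_p\cong\bN_p\oplus\bN_p^*$. By \cite[\S6(viii)]{BFN}, the variety $\MC(H^0,\bN_p)$ depends only on $\bM_p$.

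Let $\cA_H=\cA(H^0,\bN_p)\subset\CC(\fz)[Y_Z]$. We write $W_H$, $\kappa^H_\nu$, $m^H_{\nu,f}$ for the objects of \S\ref{sub:leading} attached to $(H^0,\bN_p)$. From \eqref{eq:kappa} and \eqref{eq:decomp} we get
\begin{equation}\label{eq:match}
 \sigma_\bU(\kappa_\nu|_\fz\,e^\nu)=\pm\kappa^H_\nu e^\nu\qquad(\nu\in Y_Z).
\end{equation}
Indeed, $\sigma_\bU$ turns the factor of $\bU$ into that of $\bU^*$ up to sign. The factor of $\g/\h$ in the numerator then cancels the one in the denominator, again up to sign. In the same way, the function $\Delta$ of $(G,\bN)$ restricts to that of $(H^0,\bN_p)$. So $\sigma_\bU$ carries the grading of the former to that of the latter. It commutes with $N_H(Z)$.

\subsection{Stabilizers of rank one}

Suppose $\rank H=1$. We use $t$, $x$, $\Delta_0$, $v_c$ as in Lemma~\ref{lem:rankone}, for $(H^0,\bN_p)$. Let
\[
 R=\sigma_\bU\varphi_p(\cA)\subset\CC[t^{\pm1},x^{\pm1}]^{W_H}.
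\]
It is a finitely generated graded Poisson algebra satisfying \eqref{eq:degree}.

\begin{Proposition}\label{prop:rankone}
If $\Delta_0\ne-2$, then $R\subset\cA_H$. If $\Delta_0=-2$, there is a unique $c=\pm1$ such that the substitution $x\mapsto cx$ maps $R$ into $\cA_H$.
\end{Proposition}

\begin{proof}
If $\Delta_0\ge0$, the assertion follows from \eqref{eq:degree} and Lemma~\ref{lem:rankone}(1).

Assume $\Delta_0<0$. Then $\deg x=0$, and $W_H$ is generated by $(t,x)\mapsto(-t,x^{-1})$. We have $t^2\in R$, by restricting an invariant quadratic form on $\ft$. Since $R$ spans $\CC[t^{\pm1},x^{\pm1}]$ over $\CC[t^{\pm1}]$, taking invariants gives
\[
 R[t^{-2}]=\CC[t^{\pm1},x^{\pm1}]^{W_H}.
\]
By Lemma~\ref{lem:phi}(2), $R$ contains an element $f_0=t^{\Delta_0}F_0(x)$ with $\wid(f_0)=1$. By invariance, both $x$ and $x^{-1}$ occur in $F_0$.

Let $\tilde R$ be the normalization of $R$. It is graded, and it is Poisson by \cite{Ka2}. It also satisfies \eqref{eq:degree}. To see this, take a nonzero homogeneous $g$ in the conductor, apply \eqref{eq:degree} to $gf^k$, and let $k\to\infty$. Here we use that $\wid$ is additive on homogeneous invariants.

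The ring $\tilde R$ is cut out of $R[t^{-2}]$ by the valuations of the irreducible components of $\{t^2=0\}\subset\Spec\tilde R$. Extend one of them to a valuation $v$ of $\CC(t,x)$ with value group $\ZZ$, and let $e\le2$ be the ramification index. The valuation $v$ is invariant under scaling of $t$, so $v(f)$ is the minimum over the homogeneous components of $f$. Therefore $v$ is determined by
\[
 v(t^nF(x))=na+b\ord_cF,
\]
where $a>0$ and $b\ge0$ are coprime integers and $c\in\mathbb P^1$. If $b=0$ or $c\in\{0,\infty\}$, then $v(f_0)<0$, which is impossible. Hence $b>0$ and $c\in\CC^\times$.

The form $dt\wedge dx/x$ has order $a+b-1$ along $v$, hence order $(a+b)/e-1$ along the divisor in $\Spec\tilde R$. This order is at most $0$, since the inverse of the form is the Poisson bivector. It follows that $a=b=1$ and $e=2$. Ramification means that $v$ is $W_H$-invariant, so $c=\pm1$ and $v=v_c$. We have shown that
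\[
 \tilde R=\{f\in\CC[t^{\pm1},x^{\pm1}]^{W_H}\mid v_c(f)\ge0\text{ for }c\in I\}
\]
for a subset $I\subset\{\pm1\}$.

The set $I$ is not empty, as $t^{-2}$ violates \eqref{eq:degree}. If $I=\{c\}$, then $(x+x^{-1}-2c)/t^2\in\tilde R$, and \eqref{eq:degree} gives $\Delta_0=-2$. If $I=\{\pm1\}$, then $F_0$ vanishes to order $|\Delta_0|$ at both $1$ and $-1$. It has only two zeros in $\CC^\times$, so $\Delta_0=-1$. Now we apply Lemma~\ref{lem:rankone}(2),(3). The same count of zeros gives the uniqueness of $c$.
\end{proof}

\subsection{The general case}

Let $Z'\subset Z$ be a subtorus of codimension $1$. Put $G'=Z_G(Z')$ and $H'=Z_{H^0}(Z')$. The point $p$ has a closed orbit for $(G'/Z',\bN^{Z'})$. The identity component of its stabilizer is $H'/Z'$, which has rank one. Taking $Z'$-invariants in \eqref{eq:decomp}, we are in the situation of Proposition~\ref{prop:rankone}.

For a root $\beta$ of $H^0$, take $Z'=(\operatorname{Ker}\beta)^0$. Let $c_\beta$ be the sign given by that proposition if $\Delta_0=-2$, and put $c_\beta=1$ otherwise. By uniqueness, $c_\beta$ is constant on $N_H(Z)$-orbits. If $c_\beta=-1$, then $H'/Z'=\SL(2)$, so $\beta/2$ is a character of $Z$. We define an $N_H(Z)$-invariant character of $Y_Z$ by
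\[
 \tau(\nu)=\prod_{\gamma>0,\ c_\gamma=-1}(-1)^{\gamma(\nu)/2},
\]
where $\gamma$ runs over positive roots of $H^0$. We have
\begin{equation}\label{eq:tau}
 \tau(\beta^\vee)=c_\beta.
\end{equation}
Indeed, the roots $\pm\gamma\ne\pm\beta$ with $\gamma(\beta^\vee)\ne0$ are paired off by the reflection in $\beta$, and their factors cancel. We also write $\tau$ for the Poisson automorphism $e^\nu\mapsto\tau(\nu)e^\nu$, and put
\[
 \tilde\varphi_p=\tau\,\sigma_\bU\,\varphi_p.
\]

\begin{Proposition}\label{prop:regular}
The image of $\tilde\varphi_p$ is contained in $\cA(H,\bN_p)$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:phi}(1) the image is fixed by $N_H(Z)$. The ring $\cA(H,\bN_p)$ consists of the $N_H(Z)$-invariants in $\CC[\fz]\cA_H$. The latter is free over $\CC[\fz]$, hence is the intersection of its localizations at primes $P$ of height $1$. So it is enough to show that $\tilde\varphi_p(\cA)\subset\CC[\fz]_P\,\cA_H$ for each $P$.

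Generalized roots of $(H^0,\bN_p)$ and nonzero weights of $\bU$ are, up to sign, restrictions of generalized roots of $(G,\bN)$. If $D_Z|_\fz\notin P$, then $\CC[\fz]_P\,\cA_H=\CC[\fz]_P[Y_Z]$, and this contains the image.

Otherwise $P$ is the ideal of the Lie algebra of a subtorus $Z'$ as above. Let $\varphi'_p$ be the homomorphism of \S\ref{sub:def} for $(G',\bN^{Z'})$. It comes from the same $\psi_p$. Applying Lemma~\ref{lem:levi}(1) to $G$ and to $H^0$, we get
\[
 \varphi_p(\cA)\subset\CC[\fz]_P\,\varphi'_p\bigl(\cA(G',\bN^{Z'})\bigr),\qquad\CC[\fz]_P\,\cA_H=\CC[\fz]_P\,\cA(H',\bN_p^{Z'}).
\]
Write $\bU=\bU^{Z'}\oplus\bU'$ as $H'$-modules. The weights of $\bU'$ are units at $P$, so $\sigma_{\bU'}$ preserves the second ring by Lemma~\ref{lem:translate}. We are reduced to showing
\begin{equation}\label{eq:wall}
 \tau\,\sigma_{\bU^{Z'}}\,\varphi_p'\bigl(\cA(G',\bN^{Z'})\bigr)\subset\cA(H',\bN_p^{Z'}).
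\end{equation}

We apply Lemma~\ref{lem:levi}(2) to the central torus $Z'$ of $G'$ and of $H'$, with the same quotient torus. Then $\sigma_{\bU^{Z'}}\varphi'_p$ is the restriction of the tensor product of the corresponding map for $G'/Z'$ with the identity.

If $H'$ is a torus, or if its root $\beta$ has $c_\beta=1$, Proposition~\ref{prop:rankone} gives \eqref{eq:wall} without $\tau$. By \eqref{eq:tau}, $\tau$ is then a character of $\pi_1(H')$, so it preserves the right hand side. If $c_\beta=-1$, then $\tau$ is the product of $(-1)^{\beta/2}$ and a character of $\pi_1(H')$. The first factor is the substitution $x\mapsto-x$ required by Proposition~\ref{prop:rankone}. So \eqref{eq:wall} holds in all cases.
\end{proof}

\subsection{Finiteness}

\begin{Proposition}\label{prop:finite}
The ring $\cA_H$ is a finite module over $\tilde\varphi_p(\cA)$. If $N_G(Z)$ and $N_H(Z)$ have the same image in $\GL(\fz)$, then $\MC(H,\bN_p)$ is the normalization of $\overline{S_p}$.
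\end{Proposition}

\begin{proof}
Filter $\cA_H$ by the largest value of $\hgt$ on the support, where $\hgt$ is still defined by the roots of $G$. The lower terms of $m^H_{\nu,f}$ have height less than $\hgt(\nu)$.

The generalized roots of $(G,\bN)$ divide $Y_Z\otimes\mathbb R$ into finitely many relatively open rational cones $F$. By Gordan's lemma, $F\cap Y_Z$ is a finite union of sets $\nu_0+(\overline F\cap Y_Z)$ with $\nu_0\in F$. Let $\nu=\nu_0+\nu_1$ with $\nu_1\in\overline F\cap Y_Z$. The elements $\nu$ and $\nu_0$ have the same stabilizer in $W_H$, and $\kappa^H_\nu=\kappa^H_{\nu_0}\kappa^H_{\nu_1}$. We claim that
\begin{equation}\label{eq:product}
 \tilde\varphi_p(m_{\nu_1,1})\,m^H_{\nu_0,f}=\pm m^H_{\nu,f}+(\text{terms of smaller height}).
\end{equation}
By Lemma~\ref{lem:phi}(2) we need only consider products $e^{\nu'}e^{w\nu_0}$ with $\nu'\in W\nu_1$ and $w\in W_H$. Such a product has height $\hgt(\nu)$ only if $\nu'$ and $w\nu_0$ lie in a common closed Weyl chamber of $G$. This chamber also contains $w\nu_1$, so $\nu'=w\nu_1$. Now \eqref{eq:product} follows from \eqref{eq:match}.

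There are finitely many $\nu_0$, and for each of them the polynomials $f$ form a finite $\CC[\ft]^W$-module. Induction on the height gives the first assertion.

For the second, let $\Gamma$ be the common image in $\GL(\fz)$. Two general points of $\fz$ are $W$-conjugate only if they are $\Gamma$-conjugate. So $\CC(\fz)^\Gamma$ is the fraction field of the image of $\CC[\ft]^W$. The ring $\tilde\varphi_p(\cA)$ consists of $\Gamma$-invariants and spans $\CC(\fz)[Y_Z]$ over $\CC(\fz)$. Hence it spans the invariants over $\CC(\fz)^\Gamma$, and the morphism is birational onto its image. Its source is normal by \cite[Prop.~6.12]{BFN}.
\end{proof}

The homomorphism $\tilde\varphi_p$ is Poisson and graded. It extends the restriction from $\CC[\ft]^W$ to $\CC[\fz]$, and has the same kernel as $\varphi_p$. Propositions~\ref{prop:regular} and \ref{prop:finite} thus complete the proof of Theorem~\ref{thm:main}.

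\section{Applications and examples}\label{sec:appl}

\subsection{Smooth Coulomb branches}

Let a torus $T_F$ act on $\bN$, commuting with $G$. For $m\in\operatorname{Lie}T_F$, let $\MC^m$ be the fiber over $m$ of the deformation in \cite[\S3(viii)]{BFN}. Symplectic duality predicts that smoothness of $\MC^m$ is related to isolated fixed points on $\MH$.

\begin{Theorem}\label{thm:mass}
Suppose that $\bN^G=0$ and that $\MC^m$ is smooth. Then the origin is the only point of $\MH$ fixed by $\exp(\CC m)$.
\end{Theorem}

\begin{proof}
Replace $T_F$ by the Zariski closure of $\exp(\CC m)$. The coordinate ring of the deformation is the part of $\cA(G\times T_F,\bN)$ supported on $Y$. For $y\in\ft$, let $G_y=Z_G(y)$, and let $\bN_y\subset\bN$ be the kernel of $(y,m)$. Apply Lemma~\ref{lem:levi} to $G\times T_F$ and to the torus generated by $(y,m)$, and translate by $(y,m)$. We see that $\MC^m$ near its fiber over $y$ is \'etale locally isomorphic to $\MC(G_y,\bN_y)$ near its fiber over $0$. So $\MC(G_y,\bN_y)$ is smooth along that fiber, for every $y$.

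Let $[p]\ne0$ be a fixed point. The stabilizer of $p$ in $G\times T_F$ is reductive and maps onto $T_F$. We may assume that it has a maximal torus inside $T\times T_F$. Then some $(y,m)$ annihilates $p$. By Luna's criterion $(G_y\times T_F)p$ is closed. This orbit equals $G_yp$, so $p$ defines a point of the Higgs branch of $(G_y,\bN_y)$.

Suppose $\rank H<\rank G$. Theorem~\ref{thm:main} gives a leaf of $\MC(G_y,\bN_y)$ which is not open. Its closure meets the fiber over $0$, since the integrable system of any Coulomb branch is surjective. It consists of singular points, because the smooth locus is symplectic \cite[Prop.~6.15]{BFN}. This is a contradiction.

Suppose $\rank H=\rank G$. Then $T\times T_F$ fixes $p$, so it fixes a nonzero vector of $\bN$. As $\bN^G=0$, some root $\alpha$ and its negative are weights of $\bN^{T_F}$. Take $y$ general in $\operatorname{Ker}\alpha$. By Lemma~\ref{lem:levi}(2), $\MC(G_y,\bN_y)$ is \'etale locally the product of a smooth variety and the Coulomb branch of a semisimple group of rank one with $\Delta_0\ge0$. The latter is the surface $\xi^2=\delta\eta^2-\delta^{\Delta_0+1}$ \cite[Lemma~6.9]{BFN}. It has a singular point with $\delta=0$, which is again a contradiction.
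\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
Trivial summands do not affect $\MC$, so we assume $\bN^G=0$. Theorem~\ref{thm:mass} with $m=0$ gives $\MH=\{0\}$.

By the Hilbert--Mumford criterion, $\mu^{-1}(0)$ is then a finite union of sets $GC$. Here $C$ is an irreducible subvariety of $\mu^{-1}(0)$ contained in the positive part of $\bM$ for some cocharacter. This positive part is isotropic. At a general point $q\in C$, the tangent space of $GC$ is $\g q+T_qC$. It is isotropic too, because $\mu$ vanishes on $C$. Hence $\dim\mu^{-1}(0)\le\dim\bN$.

If there were infinitely many orbits in $\bN$, some locally closed irreducible subset $B$ would consist of orbits of a fixed dimension $d<\dim B$. The part of $\mu^{-1}(0)$ over $B$ would have dimension $\dim B+\dim\bN-d>\dim\bN$.
\end{proof}

\subsection{Examples}\label{sub:examples}

\begin{Example}
For a quiver gauge theory, a point of $\MH$ is a semisimple module over the preprojective algebra. The pair $(H,\bM_p)$ is again of quiver type, for the Ext-quiver of the module. So the Coulomb branch of every Ext-quiver maps finitely onto a leaf closure, for any quiver and any dimension vectors.

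For instance, let $G=\GL(k)$ and $\bN=(\CC^k)^{\oplus n}$. A point of rank $j$ has $H=\GL(k-j)$ with $n-2j$ vector representations, up to trivial summands. By Proposition~\ref{prop:finite}, the Coulomb branch of this theory is the normalization of $\overline{S_p}$. This agrees with \cite{MW}.
\end{Example}

\begin{Example}
Let $G=\SL(k)$ and $\bN=(\CC^k)^{\oplus n}$ with $k\le n<2k-2$. The theory is bad, as $\Delta(1,0,\dots,0,-1)=n-2k+2<0$. A matrix $v$ of rank $k$ gives a stable point $(v,0)$. Hence $\MC$ has a zero-dimensional leaf, although it has functions of negative degree. This is the $3$-dimensional counterpart of the baryonic root of \cite{APS}.
\end{Example}

\begin{Example}
Let $G=\SL(3)$, $\bN=S^2\CC^3$ and $p=(v,0)$ with $v$ nondegenerate. Then $H=\SO(3)$ and $\bN_p$ is trivial, so the Coulomb branch of the pure $\SO(3)$ theory maps onto a leaf closure. The group $Z_G(Z)/Z=\CC^\times$ acts on $\bN^Z$ with weights $-1$ and $2$. So the transversal slice is the $A_2$ singularity. On the other hand, the group $N_G(H)/H$ proposed for the slice in \cite[\S2(ii)]{Nak} is finite.
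\end{Example}

\begin{Example}
For $\bN=\g$ every stabilizer $H$ contains a maximal torus, so every $S_\Sigma$ is the open leaf. Thus $\Sigma\mapsto S_\Sigma$ need not be injective.

Next let $G=\GL(2)$ and $\bN=S^3\CC^2\otimes\det^{-1}$, a faithful representation. There are four orbits in $\bN$, and $\mu^{-1}(0)$ is the union of their conormal bundles. For the zero orbit and the open orbit, the center contracts the conormal bundle to the origin. For the other two, the cocharacter $(1,-1)$ contracts the conormal spaces at $e_1^3$ and $e_1^2e_2$, where $e_1,e_2$ is the standard basis. So $\MH=\{0\}$. We have
\[
 \Delta(a,b)=\tfrac12\bigl(|2a-b|+|a|+|b|+|2b-a|\bigr)-|a-b|.
\]
In the dominant chamber, $\Delta$ is linear on the unimodular cones between consecutive vectors in
\[
 (1,1),\quad(2,1),\quad(1,0),\quad(0,-1),\quad(-1,-2),\quad(-1,-1).
\]
Its values on these vectors are $2,2,1,1,2,2$. Hence all nonconstant homogeneous functions on $\MC$ have degree at least $1$. As the bracket has degree $-1$, the cone point is a leaf. So $\MC$ is singular, and $\Sigma\mapsto S_\Sigma$ is not surjective.
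\end{Example}

\end{document}
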